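\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{\textbf{Lemma}}[section]
\newtheorem{prop}[lemma]{\textbf{Proposition}}
\newtheorem{cor}[lemma]{\textbf{Corollary}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Stable solutions and vortices in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the stable solutions of the self-dual abelian Yang-Mills-Higgs equations on $\R^4$ with quadratic energy growth. They are vortices for some orthogonal complex structure, and they correspond to algebraic curves. On $\R^3$ such solutions are two-dimensional. No assumption is made on the multiplicity.
\end{abstract}
\tableofcontents

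\section{Introduction}

Let $L$ be a Hermitian line bundle over a Riemannian manifold $X$. For a unitary connection $A$ and a section $v$ we write $\nabla=\nabla_A$ and
$$F=iF_A,\qquad h=\tfrac12(1-|v|^2),\qquad \theta=\im(\bar v\,\nabla v).$$
Locally $\nabla=d-i\alpha$ and $F=d\alpha$ for a real one-form $\alpha$. The self-dual Yang-Mills-Higgs functional is the integral of the density
$$e(A,v)=|F|^2+|\nabla v|^2+h^2,$$
and its critical points satisfy
\begin{equation}\label{EL}
\nabla^*\nabla v=hv,\qquad d^*F=\theta.
\end{equation}
By a \emph{solution} we mean a smooth solution of (\ref{EL}). It is \emph{stable} if the second variation is nonnegative on compactly supported variations. It is \emph{minimizing} if no compactly supported change lowers the energy.

The basic examples come from first order equations. Let $X=\R^n/\Gamma$ for a discrete, possibly trivial, subgroup $\Gamma$. We call $(A,v)$ a \emph{vortex} if there is an isometric linear identification $\R^n\cong\C^m\times\R^{n-2m}$, $m\geq0$, such that $\nabla v$ and $F$ have no components in the directions of the second factor and
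\begin{equation}\label{vortex}
\bar\partial_Av=0,\qquad F^{0,2}=0,\qquad \Lambda F=h.
\end{equation}
Here $\Lambda F=\sum_jF(\partial_{x_j},\partial_{y_j})$ in coordinates $z_j=x_j+iy_j$ on $\C^m$. The complex structure is not prescribed, so antivortices are included.

On the plane the theory is complete. Taubes \cite{taubes1} proved that every solution of finite energy is a vortex, and the $N$-vortices modulo gauge form the symmetric product $S^N\C$, see \cite{jaffe-taubes}. Vortices on closed K\"ahler manifolds were classified by Bradlow and Garc\'ia-Prada \cite{bradlow,garcia-prada}, and vortices on the cylinder by Frauenfelder \cite{frauenfelder}. These results concern the first order equations only. Already on the cylinder there are other solutions of finite energy, for instance $v=\tanh(s/2)$ with the trivial connection. So one asks whether vortices account for all \emph{stable} solutions. Cheng \cite{cheng} proved this, when $v\not\equiv0$, on the round two-sphere and on flat two-tori.

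The question matters most in higher dimensions. Pigati and Stern \cite{pigati-stern} showed that solutions of the rescaled equations concentrate along minimal varieties of codimension two. The local models for this process are solutions on $\R^n$ whose energy in the ball $B_R$ is $O(R^{n-2})$. Classifying the stable ones is the codimension two counterpart of De Giorgi's problem for the Allen-Cahn equation. For $n\le4$ all these models satisfy
\begin{equation}\label{G}
\int_{B_R}e(A,v)\le CR^2,\qquad R\geq1.
\end{equation}
Our main result is the following.

\medskip\noindent
\textbf{Theorem A} \emph{Let $(A,v)$ be a solution on $X=\R^n/\Gamma$ which satisfies (\ref{G}), with $v\not\equiv0$. Then the following are equivalent.}
\begin{description}
\item[(i)] \emph{$(A,v)$ is stable.}
\item[(ii)] \emph{$(A,v)$ is minimizing.}
\item[(iii)] \emph{$(A,v)$ is a vortex.}
\end{description}

On $\R^3$ and $\R^4$ the condition $v\not\equiv0$ follows from (\ref{G}). Theorem A leads to a four-dimensional version of the classification of Jaffe and Taubes.

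\medskip\noindent
\textbf{Theorem B} \emph{For every nonzero polynomial $g$ on $\C^2$ there is a solution of (\ref{vortex}) on $\C^2$, unique up to gauge, which satisfies (\ref{G}) and has the same zero divisor as $g$. For this solution}
$$\lim_{R\to\infty}\frac1{\pi R^2}\int_{B_R}e(A,v)=2\pi\deg g.$$
\emph{Every stable solution on $\R^4$ which satisfies (\ref{G}) is one of these, for some isometric linear identification $\R^4\cong\C^2$.}

\begin{cor}\label{cor}
\emph{(a)} A stable solution on $\R^3$ which satisfies (\ref{G}) is, up to rotation and gauge, a planar vortex extended constantly in the third variable. If its energy in $B_R$ is $O(R)$, the planar vortex is one of the $N$-vortices of Jaffe and Taubes.

\emph{(b)} On a flat torus of any dimension, on the plane and on the cylinder, every stable solution with $v\not\equiv0$ and bounded energy density is a minimizing vortex.
\end{cor}

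The closest earlier result on $\R^n$ that we know is due to De Philippis, Halavati and Pigati \cite{dhp}. They treat solutions whose energy at infinity is close to that of a single flat vortex sheet. They show that these are two-dimensional if $n\le4$, and in every dimension if they are minimizing. We assume stability instead and allow any multiplicity. Nonplanar solutions on $\R^4$ were constructed by Liu, Ma, Wei and Wu \cite{lmww} and proved to be stable by Liu, Wei and Ye \cite{lwy}. Taubes \cite{taubes3} studied the first order equations on $\C^2$ under quadratic growth and showed that the zero set is algebraic. We include a short proof of this in Section~\ref{B}. The main new point is the implication (i) $\Rightarrow$ (iii). It is the gauge theoretic analogue of Micallef's theorem \cite{micallef} that complete oriented parabolic stable minimal surfaces in $\R^4$ are holomorphic.

The idea of the proof is as follows. An infinitesimal translation changes $v$ by $\nabla_av$. We change $v$ by $i\nabla_av$ instead. This imitates Micallef's use of the complex structure of the normal bundle. There is no local formula for the matching change of the connection, so we obtain it by inverting the scalar operator $-\Delta+|v|^2$. The result is a field of nonnegative Hermitian matrices whose imaginary part is $F$. We then sum the second variations over $a$, in the manner of Lawson and Simons \cite{lawson-simons}. Up to a cutoff error the sum is nonpositive. It vanishes only if the covectors $\nabla v(x)$, $x\in X$, span an isotropic subspace of $\C^n$, and this subspace defines the complex structure. The cutoff error is removed by the logarithmic cutoff familiar from the Allen-Cahn equation \cite{ambrosio-cabre}.

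We prove Theorem A and Corollary~\ref{cor} in Section~\ref{A}, and Theorem B in Section~\ref{B}. Section~\ref{further} discusses extensions and open cases. In the Appendix we use a different argument to extend Cheng's theorem to all closed Riemann surfaces.

\section{Proof of Theorem A}\label{A}

We use orthonormal linear coordinates on $X$, abbreviate $v_k=\nabla_kv$, and sum over repeated indices. Products such as $\bar v_jv_k$ denote the Hermitian product on $L$. With our conventions $[\nabla_j,\nabla_k]=-iF_{jk}$.

\subsection{The differentiated equations}

Define
$$\K=-\Delta+|v|^2,\qquad \mathcal L=\nabla^*\nabla+|v|^2-h,\qquad G_{jk}=\bar v_jv_k.$$
The operator $\K$ acts on functions, and componentwise on forms and matrices. The operator $\mathcal L$ acts on sections of $L$ and is complex linear. For every pair $(A,v)$ we have
\begin{equation}\label{dtheta}
(d\theta)_{jk}=2\im G_{jk}-|v|^2F_{jk}.
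\end{equation}

\begin{lemma}\label{diff}
A solution satisfies
$$\K h=|\nabla v|^2,\qquad \K F_{jk}=2\im G_{jk},\qquad \mathcal Lv_a=-2iF_{ak}v_k.$$
\end{lemma}
\textbf{Proof: }The first identity is $-\Delta h=\frac12\Delta|v|^2=|\nabla v|^2-h|v|^2$. Since $dF=0$ we have $-\Delta F=dd^*F=d\theta$, so (\ref{dtheta}) gives the second. Commuting derivatives twice we find
$$\nabla^*\nabla v_a=\nabla_a(hv)+i(\partial_kF_{ka})v+2iF_{ka}v_k.$$
Now $\partial_ah=-\re(\bar vv_a)$ and $\partial_kF_{ka}=-\im(\bar vv_a)$. Hence the first two terms on the right add up to $(h-|v|^2)v_a$. \hfill$\square$

\subsection{The second variation}

Let $\xi=(b,\psi)$ be a compactly supported pair of a real one-form and a section. The coefficient of $t^2$ in the energy of $(\nabla-itb,\,v+t\psi)$ is
$$Q(\xi)=\int|db|^2+|\nabla\psi-ibv|^2+2b_k\im(\bar v_k\psi)+\big(\re\bar v\psi\big)^2-h|\psi|^2.$$
Stability means $Q\geq0$. We add the usual gauge fixing term, as in \cite{gustafson-sigal}, and put
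$$\widetilde Q(\xi)=Q(\xi)+\int\big(\dv b-\im\bar v\psi\big)^2\;\geq\;Q(\xi).$$
For any smooth $\xi=(b,\psi)$ define
\begin{equation}\label{J}
\mathcal J\xi=\Big(\big(\K b_k-2\im(\bar\psi v_k)\big)dx_k,\;\;\mathcal L\psi+2ib_kv_k\Big).
\end{equation}

\begin{lemma}\label{ims}
For smooth $\xi$ and a compactly supported Lipschitz function $f$,
$$\widetilde Q(f\xi)=\int|df|^2|\xi|^2+f^2\langle\mathcal J\xi,\xi\rangle,$$
where $\langle\,,\rangle$ is the real inner product.
\end{lemma}
\textbf{Proof: }First let $\xi$ have compact support. The mixed term in $|\nabla\psi-ibv|^2$ is $2b_k\im(\overline{\nabla_k\psi}\,v)$. Integration by parts turns it into
$$2\dv b\,\im(\bar v\psi)-2b_k\im(\bar\psi v_k).$$
The first summand cancels the mixed term of the gauge fixing square. Moreover $\int|db|^2+(\dv b)^2=\int|\nabla b|^2$, and $(\re\bar v\psi)^2+(\im\bar v\psi)^2=|v|^2|\psi|^2$. Therefore
$$\widetilde Q(\xi)=\int|\nabla b|^2+|v|^2|b|^2+|\nabla\psi|^2+(|v|^2-h)|\psi|^2-4b_k\im(\bar\psi v_k).$$
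This is the quadratic form of $\mathcal J$, which equals $\nabla^*\nabla$ plus a symmetric term of order zero. For general $\xi$, apply it to $f\xi$ and use
$$\int|\nabla(f\xi)|^2=\int|df|^2|\xi|^2+f^2\langle\nabla^*\nabla\xi,\xi\rangle.$$
\hfill$\square$

\subsection{A Hermitian extension of the curvature}

From now on $(A,v)$ is as in Theorem A. Let $r$ be the distance from the centre of the balls in (\ref{G}). For $R\geq2$ let $f_R$ equal $1$ for $r\le R$, equal $2-\log r/\log R$ for $R\le r\le R^2$, and vanish for $r\geq R^2$. Summing (\ref{G}) over dyadic annuli gives
\begin{equation}\label{cut}
\int|df_R|^2\,e(A,v)\le\frac C{\log R}.
\end{equation}

\begin{lemma}\label{liouville}
Let $w$ be a smooth real function with $w^2\le Ce(A,v)$. If $\K w\geq0$, then $w\geq0$. In particular, if $\K w=0$, then $w=0$.
\end{lemma}
\textbf{Proof: }Put $w_-=\max\{-w,0\}$. Multiplying $\K w\geq0$ by $f_R^2w_-$ and integrating, we obtain
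$$\int|d(f_Rw_-)|^2+|v|^2f_R^2w_-^2\le\int|df_R|^2w_-^2.$$
The right hand side tends to zero by (\ref{cut}). So $w_-$ is constant and $vw_-=0$. Since $v\not\equiv0$, the constant is zero. \hfill$\square$

\medskip
Lemmas~\ref{diff} and \ref{liouville} show that $h\geq0$. The next proposition refines the bound $|F|\le h$ of \cite{jaffe-taubes,pigati-stern}. For a Hermitian matrix $P$ and $\zeta\in\C^n$ we write $P[\zeta]=\bar\zeta_jP_{jk}\zeta_k$. Thus $G[\zeta]=|\zeta_kv_k|^2$.

\begin{prop}\label{P}
There is a smooth field $P$ of nonnegative Hermitian $n\times n$ matrices on $X$ such that
$$\K P=2G,\qquad \im P=F,\qquad \operatorname{tr}P=2h.$$
If $P(x)[\zeta]=0$ for some $x\in X$ and $\zeta\in\C^n$, then $\zeta_kv_k$ vanishes identically on $X$.
\end{prop}
\textbf{Proof: }Exhaust $X$ by smooth bounded domains $\Omega_\nu$, and let $P_\nu$ solve $\K P_\nu=2G$ on $\Omega_\nu$ with zero boundary values. If $X$ is compact take $\Omega_\nu=X$; there $\K$ is invertible because $v\not\equiv0$. The matrices $P_\nu$ are Hermitian. For constant $\zeta$ we have
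$$0\le\K\big(P_\nu[\zeta]\big)=2|\zeta_kv_k|^2\le\K\big(2|\zeta|^2h\big).$$
Since $h\geq0$, the maximum principle gives $0\le P_\nu[\zeta]\le2|\zeta|^2h$. By elliptic estimates a subsequence converges in $C^\infty_{loc}$ to a solution of $\K P=2G$ with the same bounds.

By Lemma~\ref{diff} the functions $\im P_{jk}-F_{jk}$ and $\operatorname{tr}P-2h$ lie in the kernel of $\K$. Their squares are bounded by a multiple of $e(A,v)$, so they vanish by Lemma~\ref{liouville}.

Finally, $P[\zeta]$ is a nonnegative supersolution for $\K$. If it has a zero, it vanishes identically by the strong maximum principle. Then $2|\zeta_kv_k|^2=\K(P[\zeta])=0$. \hfill$\square$

\subsection{The stability inequality}

For $x\in X$ choose a unit vector in $L_x$, and use it to regard
$$\zeta(x)=(v_1(x),\dots,v_n(x))$$
as an element of $\C^n$. The function
$$\mathcal D(x)=P(x)[\zeta(x)]=\bar v_aP_{ak}v_k\geq0$$
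does not depend on this choice.

\begin{prop}\label{ineq}
If $(A,v)$ is stable, then every compactly supported Lipschitz function $f$ satisfies
$$\int f^2\,\mathcal D\le2\int|df|^2\,e(A,v).$$
\end{prop}
\textbf{Proof: }For $a=1,\dots,n$ consider the variation
$$\xi^a=(b^a,\psi^a),\qquad b^a=-\re P_{ak}\,dx_k,\qquad\psi^a=iv_a.$$
The first component of $\mathcal J\xi^a$ vanishes, because
$$\K b^a_k=-2\re G_{ak}=2\im\big(\overline{iv_a}\,v_k\big).$$
For the second component we use the complex linearity of $\mathcal L$, Lemma~\ref{diff} and $F=\im P$:
$$\mathcal L(iv_a)+2ib^a_kv_k=2F_{ak}v_k-2i\re P_{ak}\,v_k=-2iP_{ak}v_k.$$
Consequently
$$\sum_a\langle\mathcal J\xi^a,\xi^a\rangle=\re\big(\overline{iv_a}\,(-2i)P_{ak}v_k\big)=-2\mathcal D.$$
Since $P$ is nonnegative, $\sum_{a,k}|P_{ak}|^2\le(\operatorname{tr}P)^2=4h^2$. Hence
$$\sum_a|\xi^a|^2\le|\nabla v|^2+4h^2\le4e(A,v).$$
By approximation, stability gives $\widetilde Q(f\xi^a)\geq0$ also for Lipschitz $f$. Lemma~\ref{ims} now yields
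$$0\le\sum_a\widetilde Q(f\xi^a)\le4\int|df|^2e(A,v)-2\int f^2\mathcal D.$$
\hfill$\square$

\subsection{The complex structure}

\textbf{Proof of Theorem A: }Clearly (ii) implies (i). The other two implications take three steps.

\medskip\noindent
\textbf{Step 1: }\emph{If $(A,v)$ is stable, there are orthonormal linear coordinates $x_1,y_1,\dots,x_m,y_m,t_1,\dots,t_{n-2m}$ in which $\nabla v$ is everywhere a combination of $dz_1,\dots,dz_m$.}

\medskip
Proposition~\ref{ineq} and (\ref{cut}) show that $\mathcal D\equiv0$. Apply the last assertion of Proposition~\ref{P} at a point $x$ with $\zeta=\zeta(x)$. We obtain
$$\zeta_k(x)\,\zeta_k(y)=0\qquad\text{for all }x,y\in X.$$
So the complex span $U\subset\C^n$ of the vectors $\zeta(x)$ is isotropic for the complex bilinear extension of the Euclidean product.

Choose a basis $u_1,\dots,u_m$ of $U$ which is orthogonal for the Hermitian product, with $|u_j|^2=2$. The relations $u_j\cdot u_k=0$ and $\bar u_j\cdot u_k=2\delta_{jk}$ say that the $2m$ real covectors $\re u_j$, $\im u_j$ are orthonormal. Complete them to an orthonormal basis. In the corresponding coordinates $u_j=dz_j$.

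\medskip\noindent
\textbf{Step 2: }\emph{(i) implies (iii).}

\medskip
By Step 1, $\nabla v$ has no $dt$-components and $\bar\partial_Av=0$. The second identity of Lemma~\ref{diff} reads
$$\K F=i\,\nabla v\wedge\overline{\nabla v}.$$
The right hand side is a $(1,1)$-form in the variables $z$, and its image under $\Lambda$ is $|\nabla v|^2=\K h$. Hence $\K$ annihilates the components of $F$ which involve some $dt_l$, the components of $F^{0,2}$, and the function $\Lambda F-h$. All of these vanish by Lemma~\ref{liouville}.

\medskip\noindent
\textbf{Step 3: }\emph{(iii) implies (ii).}

\medskip
This is the Bogomolny argument, compare \cite{bradlow}. Put $\omega=\sum dx_j\wedge dy_j$ and $dt=dt_1\wedge\dots\wedge dt_{n-2m}$. For an arbitrary pair $(A,v)$ define functions $q$ and $\tau$ by
$$q\,dvol=F\wedge F\wedge\frac{\omega^{m-2}}{(m-2)!}\wedge dt,\qquad \tau=\Lambda(F+d\theta)-q,$$
with $q=0$ if $m\le1$. Let $\nabla'v$ and $F'$ be the parts of $\nabla v$ and $F$ without $dt$-components. By (\ref{dtheta}) and linear algebra,
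$$|\nabla'v|^2=2|\bar\partial_Av|^2+\Lambda d\theta+|v|^2\Lambda F,\qquad |F'|^2=(\Lambda F)^2+4|F^{0,2}|^2-q.$$
Therefore
\begin{equation}\label{bog}
e(A,v)\geq2|\bar\partial_Av|^2+4|F^{0,2}|^2+(\Lambda F-h)^2+\tau.
\end{equation}
In particular $e(A,v)\geq\tau$, with equality for a vortex. By Stokes' theorem a compactly supported change of $(A,v)$ does not alter the integral of $\tau$. So a vortex is minimizing. \hfill$\square$

\medskip\noindent
\textbf{Proof of Corollary~\ref{cor}: }On $\R^3$ we have $m\le1$. So there is a direction $t$ with $\nabla_tv=0$ and $\iota_{\partial_t}F=0$. In a gauge with $\alpha(\partial_t)=0$ the pair is independent of $t$ and solves the planar vortex equations. If its energy in $B_R$ is $O(R)$, the planar energy is finite and \cite{jaffe-taubes} applies. In (b) the volume of $B_R$ is $O(R^2)$, so (\ref{G}) holds. \hfill$\square$

\section{Proof of Theorem B}\label{B}

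\subsection{Reduction to a scalar equation}

By Theorem A a stable solution on $\R^4$ with (\ref{G}) is a vortex. If $m<2$ we extend the complex structure orthogonally to $\R^4$, and (\ref{vortex}) continues to hold. So it remains to classify the solutions of (\ref{vortex}) on $\C^2$ which satisfy (\ref{G}).

Since $F^{0,2}=0$, the bundle $L$ is holomorphic, and hence holomorphically trivial. Choose a holomorphic frame $s$ and write $|s|^2=e^{-\varphi}$ and $v=gs$ with $g$ entire. Then $F=i\partial\bar\partial\varphi$, and the last equation in (\ref{vortex}) becomes the Kazdan-Warner type equation
\begin{equation}\label{KW}
\Delta\varphi=1-|g|^2e^{-\varphi}=2h.
\end{equation}
Conversely, a smooth solution of (\ref{KW}) defines a vortex, and the pair $(g,\varphi)$ determines the vortex up to gauge. By changing $s$ we can replace $g$ by any entire function with the same divisor.

Denote by $M_u(R)$ the mean of $u$ over the sphere of radius $R$. For subharmonic $u$ we have Jensen's formula
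\begin{equation}\label{jensen}
M_u(R)-M_u(1)=\frac1{2\pi^2}\int_1^R\frac{\Delta u(B_r)}{r^3}\,dr.
\end{equation}
We use three classical facts.
\begin{itemize}
\item The area measure $\mu_g$ of the divisor of $g$, counted with multiplicity, satisfies $\Delta\log|g|^2=4\pi\mu_g$, and $\mu_g(B_r)/r^2$ is nondecreasing \cite{lelong}.
\item If $\mu_g(B_r)/r^2$ is bounded, the divisor is that of a polynomial \cite{stoll}.
\item A sequence of subharmonic functions which is locally uniformly bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{loc}$ \cite[Theorem 4.1.9]{hormander}.
\end{itemize}
For a test function $\chi$ we write $\chi_R(x)=\chi(x/R)$.

\subsection{Vortices and algebraic curves}

\textbf{Proof of Theorem B: }The proof has four steps.

\medskip\noindent
\textbf{Step 1: }\emph{A vortex with (\ref{G}) satisfies}
\begin{equation}\label{hbound}
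\int_{B_R}h\le CR^2,\qquad M_\varphi(R)\le C\log R\qquad(R\geq2),
\end{equation}
\emph{and its divisor is algebraic.}

\medskip
A vortex is minimizing, hence a solution. So $0\le h\le\frac12$ by Section~\ref{A}. Lemma~\ref{diff} gives
$$h=2h^2+|v|^2h=2h^2+|\nabla v|^2+\Delta h.$$
Integrate this against $\chi_R$, where $\chi\geq0$ and $\chi=1$ on $B_1$. Since $\int|\Delta\chi_R|=O(R^2)$, we obtain the first bound. The second follows from (\ref{KW}) and (\ref{jensen}).

Since $|v|\le1$ we have $\log|g|^2\le\varphi$, so $M_{\log|g|^2}(R)\le C\log R$. By (\ref{jensen}) the nondecreasing function $\mu_g(B_r)/r^2$ is bounded. Hence the divisor is algebraic.

\medskip\noindent
\textbf{Step 2: }\emph{For a polynomial $g\neq0$, equation (\ref{KW}) has a smooth solution with}
\begin{equation}\label{sandwich}
\log|g|^2\le\varphi\le\log S,\qquad S=\sum_\gamma8^{|\gamma|}|\partial^\gamma g|^2,
\end{equation}
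\emph{where the sum runs over all holomorphic multi-indices.}

\medskip
The function $S$ is positive, since some derivative of $g$ is a nonzero constant. Each $\gamma\neq0$ arises in at most two ways by raising an entry of another multi-index. Hence
$$\Delta S=4\sum_{\gamma,j}8^{|\gamma|}|\partial_j\partial^\gamma g|^2\le S-|g|^2.$$
It follows that $\Delta\log S\le\Delta S/S\le1-|g|^2/S$, so $\log S$ is a supersolution of (\ref{KW}). On $B_R$ the solution of $\Delta u=1$ with boundary values $\log S$ is a subsolution which lies below $\log S$. So (\ref{KW}) has a solution $\varphi_R\le\log S$ on $B_R$ with these boundary values.

On the open set where $\log|g|^2>\varphi_R$, the difference $\log|g|^2-\varphi_R$ is subharmonic, and it vanishes on the boundary of this set. So the set is empty. Thus $\varphi_R$ satisfies (\ref{sandwich}) and $0\le\Delta\varphi_R\le1$. The functions $\varphi_R$ are therefore bounded in $L^1_{loc}$, and then in $W^{2,p}_{loc}$ for all $p<\infty$. A subsequence converges to the required solution.

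\medskip\noindent
\textbf{Step 3: }\emph{The vortex of Step 2 has the energy growth stated in the theorem.}

\medskip
Let $N=\deg g$, and let $g_N$ be the homogeneous part of $g$ of degree $N$. Put
$$\varphi^R(x)=\varphi(Rx)-2N\log R.$$
These functions are subharmonic. By (\ref{sandwich}) they are locally uniformly bounded above and converge almost everywhere to $\log|g_N|^2$. Hence they converge in $L^1_{loc}$. For every test function $\chi$ we obtain
\begin{equation}\label{hlim}
R^{-2}\int\chi_R\,h=\frac12\int\varphi^R\Delta\chi\;\longrightarrow\;2\pi\int\chi\,d\mu_{g_N}.
\end{equation}
In particular $\int_{B_R}h=O(R^2)$.

For a vortex, equality holds in (\ref{bog}), and $\Lambda d\theta=|\nabla v|^2-|v|^2h=-\Delta h$. So
$$e(A,v)=h-\Delta h-*(F\wedge F).$$
The second term contributes $\int h\,\Delta\chi_R=O(1)$ to $\int\chi_Re(A,v)$.

To treat the third term, fix a ball $B$ containing the support of $\chi$. Since $h^2\le h$, the $L^2$-norm of $\Delta\varphi^R$ on any fixed ball is $O(R)$. The interior elliptic estimate and the $L^1_{loc}$-bound give $\|\varphi^R\|_{W^{2,2}(B)}=O(R)$. The interpolation inequality
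$$\|u\|_{L^2(B)}\le\epsilon\|u\|_{W^{2,2}(B)}+C_\epsilon\|u\|_{L^1(B)}$$
then gives $\|\varphi^R\|_{L^2(B)}=o(R)$. Therefore
$$\int\chi_R\,F\wedge F=\int\varphi^R\,i\partial\bar\partial\chi\wedge i\partial\bar\partial\varphi^R=o(R^2).$$
So (\ref{hlim}) holds with $e(A,v)$ in place of $h$. The divisor of $g_N$ consists of $N$ complex lines through the origin. Its area measure gives mass $\pi N$ to $B_1$ and no mass to $\partial B_1$. This proves the formula for the limit, and with it (\ref{G}).

\medskip\noindent
\textbf{Step 4: }\emph{Uniqueness.}

\medskip
Let $\varphi$ and $\varphi'$ solve (\ref{KW}) for the same polynomial $g$, and assume that both vortices satisfy (\ref{G}). Let $v$ and $h$ belong to $\varphi$, and put $\sigma=|\varphi-\varphi'|$. By Kato's inequality,
$$\Delta\sigma\geq|g|^2\big|e^{-\varphi}-e^{-\varphi'}\big|\geq|v|^2(1-e^{-\sigma})\geq0$$
in the sense of distributions. Both solutions lie above $\log|g|^2$, so $\sigma\le\varphi+\varphi'-2\log|g|^2$. By (\ref{hbound}) this gives $M_\sigma(R)\le C\log R$. Since $\sigma$ is nonnegative and subharmonic, it follows that $\sigma\le C\log R$ on $B_R$.

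Take $\chi$ as in Step 1. Using $|v|^2=1-2h$ we get
$$\int_{B_R}(1-e^{-\sigma})\le\int\sigma\,\Delta\chi_R+2\int_{B_R}h\le CR^2\log R.$$
Since $\sigma\le(1+\sigma)(1-e^{-\sigma})$, we conclude that
$$\int_{B_R}\sigma\le CR^2(\log R)^2=o(R^4).$$
The mean value inequality now forces $\sigma=0$. \hfill$\square$

\section{Further directions}\label{further}

\subsection{Linear torus actions}

The symplectic vortex equations for linear torus actions are discussed in \cite[Section 3.1]{frauenfelder}. Suppose that the circle acts on $\C^d$ with a diagonal matrix $\rho$ of positive weights. Then the computations of Section~\ref{A} remain valid with
$$h=\tfrac12\big(1-\langle v,\rho v\rangle\big),\qquad \K=-\Delta+|\rho v|^2,\qquad G_{jk}=\langle v_j,\rho v_k\rangle,$$
where the brackets are now Hermitian. The matrix $G$ is still nonnegative, and $\mathcal D=P_{ak}G_{ak}$. For a torus of higher rank $\K$ becomes a system, which in general has no maximum principle. The statement must also change, since a decoupled pair of a vortex and an antivortex is stable. It would be interesting to know whether stable solutions always split into such pieces.

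\subsection{Faster energy growth}

Stability cannot be dropped from Theorem A, since the solution $v=\tanh(x_1/2)$ on $\R^3$ satisfies (\ref{G}). On the other hand, the proof of Theorem A uses the growth assumption only through (\ref{cut}). We do not know whether the theorem holds on $\R^3$ without it. Our argument also does not decide the case of $\R^n$ with $n\geq5$ and growth $O(R^{n-2})$. In large dimensions there are area minimizing cones of codimension two which are not complex, so we expect the classification to fail there.

\appendix
\section{Closed Riemann surfaces}

On a curved surface there are no translations. The Riemann-Roch theorem supplies test variations instead. This way of producing negative directions goes back to Taubes \cite{taubes2}.

\medskip\noindent
\textbf{Theorem C} \emph{Let $\Sigma$ be a closed connected oriented surface with any Riemannian metric. Let $L$ have degree $N\geq0$, which can be arranged by reversing the orientation. Then every stable solution with $v\not\equiv0$ satisfies $\bar\partial_Av=0$ and $*F=h$.}

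\medskip\noindent
\textbf{Proof: }The first two identities of Lemma~\ref{diff}, with the second written for the function $*F$, hold on any surface. They give
$$\K(h-*F)=2|\bar\partial_Av|^2.$$
By the strong maximum principle, either the conclusion holds or $h-*F>0$ everywhere. Assume the latter.

The energy equals $\|\mathcal S\|_{L^2}^2+2\pi N$, where $\mathcal S=(\sqrt2\,\bar\partial_Av,\,*F-h)$. Along a variation $\xi=(b,\psi)$ it is replaced by $\mathcal S+t\mathcal S_1(\xi)+t^2\mathcal S_2(\xi)$, with
\begin{align*}
\mathcal S_1(\xi)&=\big(\sqrt2(\bar\partial_A\psi-ib^{0,1}v),\;*db+\re\bar v\psi\big),\\
\mathcal S_2(\xi)&=\big(-\sqrt2\,i\,b^{0,1}\psi,\;\tfrac12|\psi|^2\big).
\end{align*}
The operator
$$D\xi=\big(\mathcal S_1(\xi),\;\dv b-\im\bar v\psi\big)$$
is elliptic. Up to terms of order zero it is the sum of $\sqrt2\,\bar\partial_A$ and $(*d,\dv)$. So its real index is $(2N+\chi(\Sigma))-\chi(\Sigma)=2N\geq0$. Because $(A,v)$ is a critical point, the nonzero element $(\mathcal S,0)$ is orthogonal to the image of $D$. Hence there is a nonzero $\xi=(b,\psi)$ in $\ker D$.

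Here $\psi\not\equiv0$. Otherwise $b$ would be a harmonic form which vanishes on the open set $\{v\neq0\}$, and $\xi$ would be zero.

Put $I\xi=(*b,i\psi)$. We have $(*b)^{0,1}=ib^{0,1}$, and $I$ interchanges the last two components of $D$ up to sign. So $I\xi$ lies in $\ker D$ as well. On this kernel $Q(\xi)=2\langle\mathcal S,\mathcal S_2(\xi)\rangle_{L^2}$. Under $I$ the first component of $\mathcal S_2$ changes sign and the second is unchanged. Thus
$$Q(\xi)+Q(I\xi)=2\int_\Sigma(*F-h)|\psi|^2<0,$$
which contradicts stability. \hfill$\square$

\end{document}
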